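\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent\textit{Proof.} }
\begin{document}

\begin{center}
\textbf{EMBEDDING WHOLE SEQUENCES: A SHARP THRESHOLD\\ IN THE RANDOM ERD\H{O}S SIMILARITY PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract.} The Kestelman-Borwein-Ditor theorem embeds a subsequence of any null sequence in any set of positive measure. Erd\H{o}s conjectured that no whole sequence embeds affinely in every such set. We solve the random form of this problem, in which the terms are perturbed independently. Each set of positive measure almost surely contains an affine copy of the perturbed sequence if and only if the number of terms in $c$ consecutive octaves is uniformly $O(c/\log\log c)$. For lacunary sequences on the other side of this threshold we prove Erd\H{o}s's conjecture itself.

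\noindent\textbf{Keywords}: Kestelman-Borwein-Ditor theorem, Erd\H{o}s similarity problem, affine group action, infinite combinatorics, measure-category duality, random covering, John-Nirenberg inequality.

\noindent\textbf{Classification}: 28A75; 26A03, 42B25, 60D05.

\head{1. Definitions and motivation}

\medskip
Our starting point is a result of Kestelman [Kes] from 1947, found again by Borwein and Ditor [BorD] in 1978. Here `quasi all' means all outside a null set in the measurable case, and all outside a meagre set in the Baire case.

\head{Theorem KBD (Kestelman-Borwein-Ditor).} \textit{Let $a_n\to0$, and let $E\subseteq\R$ be measurable or have the Baire property. Then for quasi all $x\in E$ one has $x+a_n\in E$ for infinitely many $n$.}

\bigskip
This is the combinatorial principle behind the uniform convergence theorems of regular variation. For Beurling slow variation translations must be replaced by affine maps. Bingham and Ostaszewski [BinO, Lemma 2] prove an affine form, and use it to extend Bloom's theorem on self-neglecting functions. In both forms measure and category behave alike, and in both one passes to a subsequence. We ask when the affine group allows the whole sequence to be kept.

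An \textit{affine copy} of $(a_n)$ is a set $\{x+ta_n:n\ge1\}$ with $t\neq0$. Every non-meagre Baire set contains an affine copy of every null sequence (\S5.1). For measure, translations alone never suffice (Komj\'ath [Kom]). Call $(a_n)$ \textit{universal} if every measurable set of positive measure contains an affine copy of it. The following dates from 1974 [Erd]; see [JunLM] for a survey.

\head{Conjecture (Erd\H{o}s's similarity conjecture).} \textit{No positive null sequence is universal.}

\bigskip
Falconer [Fal] and Eigen [Eig] proved this when $a_{n+1}/a_n\to1$. Bourgain [Bou] treated sums of three infinite sets, and Kolountzakis [Kol] showed that almost every dilation $t$ can always be excluded. In 2026 geometric progressions were settled in [Ope1], [Ope2] (see also the exposition [IosY]), and sequences with $a_{n+1}/a_n$ bounded below by Jiang and Xi [JiaX]. In the opposite direction, Feng, Lai and Xiong [FenLX] showed that lacunary sequences do embed once bi-Lipschitz maps are allowed; there each term may be moved separately to suit the set. For affine copies of fast sequences such as $1/n!$ or $2^{-n^2}$ the question is, to our knowledge, open.

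Let $(a_n)$ be a positive non-increasing null sequence. For integers $c\ge1$ put
\[
\omega(c):=\min\{r\ge1:\ a_{n+r}\le2^{-c}a_n\text{ for all }n\}\qquad(\min\emptyset:=\infty).
\]
Thus $\omega(c)$ is the largest number of terms in an interval $(2^{-c}s,s]$. It is non-decreasing and subadditive. Call $(a_n)$ \textit{sparse} if
\[
\omega(c)=O(c/\log\log c)\qquad(c\to\infty).\tag{$S$}
\]
This holds if $a_n/a_{n+1}\ge(\log n)^\beta$ for some $\beta>0$ and all large $n$. It fails if $a_n/a_{n+1}=(\log n)^{o(1)}$.

Now fix an integer $p\ge0$, and let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. A \textit{random perturbation} of $(a_n)$ is a sequence
\[
b_n:=a_n+\delta_nU_n,\qquad\text{where }\ a_{n+p}\le\delta_n\le a_n\tag{$P$}
\]
and the $\delta_n$ are non-random. The perturbation may be very small: $b_n=1/n!+U_n/(n+100)!$ is an example. Theorems 1 and 2 below give the following.

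\head{Dichotomy Theorem.} \textit{Let $(b_n)$ be any random perturbation of $(a_n)$. If $(a_n)$ is sparse, each set of positive measure almost surely contains an affine copy of $(b_n)$. If not, some set of positive measure almost surely contains none.}

\bigskip
In the sparse case the copy can be placed at almost every point of the set, so this is a whole-sequence form of Theorem KBD. In the non-sparse lacunary case we also prove Erd\H{o}s's conjecture with no perturbation (Theorem 3), which extends the bounded-ratio theorem. So $(S)$ marks exactly where avoiding sets cease to be stable under perturbation, and geometric decay lies only just below it. We do not decide the conjecture for sparse sequences, since the exceptional null event depends on the set; see \S5.2.

The positive half (\S2) uses the second-moment method of random covering [Kah, Ch. 11]. The covariances are controlled by a bilinear smoothing estimate and the John-Nirenberg inequality. The negative half (\S\S3,4) adapts the idea, due to [Ope1], [Ope2], of routing points through a tree of scales. All the details needed are given here.

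Throughout, $|E|$ is Lebesgue measure, $\|\cdot\|$ is the norm of $L_2(\R)$, $\hat f(\xi):=\int f(y)e^{-2\pi i\xi y}dy$, and $\sinc\zeta:=\sin(\pi\zeta)/(\pi\zeta)$.

\head{2. Extension of Theorem KBD: sparse sequences}

\head{Theorem 1 (Whole-sequence KBD).} \textit{Let $(a_n)$ be sparse, $(b_n)$ a random perturbation of it, and $E\subseteq\R$ measurable. Almost surely, for almost all $x\in E$ there are arbitrarily small $t>0$ with}
\[
x+tb_n\in E\qquad\forall\ n.
\]

The proof needs four lemmas. We may rescale so that $a_1\le1$. In this section $C$ denotes constants depending only on $p$ and $\omega(1)$. The terms halve every $\omega(1)$ steps, and at most $p$ indices satisfy $a_{n+p}\le s<a_n$. So for $s>0$, with $(e_n)$ either $(a_n)$ or $(\delta_n)$,
\[
\sum_{e_n\le s}e_n\le Cs,\qquad\sum_{e_n\ge s}\frac1{e_n}\le\frac Cs,\qquad\#\{n:2^{-c}s<e_n\le s\}\le\omega(c)+p.\tag{1}
\]

The first lemma says that two different dilations of one random point see almost uncorrelated fine structure. Let $b$ be uniform on $[a,a+\delta]$, with $0<\delta\le a$. For real $f,h\in L_2(\R)$ put
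\[
\CC(f,h)(x,t,t'):=\operatorname{Cov}\bigl(f(x+tb),\,h(x+t'b)\bigr),\qquad(x,t,t')\in\mathcal D:=\R\times[1,2]^2.
\]
By Cauchy-Schwarz, $\int_{\mathcal D}|\CC(f,h)|\le\|f\|\,\|h\|$. By Plancherel's theorem,
\[
\begin{aligned}
\int(\E f(x+tb))^2dx&=\int|\hat f(\xi)|^2\sinc^2(t\delta\xi)\,d\xi,\\
\int\Var f(x+tb)\,dx&=\int|\hat f(\xi)|^2\bigl(1-\sinc^2(t\delta\xi)\bigr)d\xi.
\end{aligned}\tag{2}
\]
Say that $f$ has \textit{order} $j\in\Z$ if $\hat f$ vanishes outside $\{2^j\le\delta|\xi|<2^{j+1}\}$.

\head{Lemma 1 (Dilation Lemma).} \textit{If $f$ and $h$ have orders $j$ and $k$, then, with $C$ absolute,}
\[
\int_{\mathcal D}|\CC(f,h)|\le C2^{-(|j|+|k|)/24}\|f\|\,\|h\|.
\]

\pf By scaling take $\delta=1$, so that $a\ge1$. By symmetry take $|k|\ge|j|$. It is then enough to obtain the factor $2^{-|k|/12}$. If $k\le0$, then $\int\Var h(x+t'b)dx\le C4^k\|h\|^2$ by (2), and Cauchy-Schwarz gives the result.

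Let $k>0$. By (2) the product of the two means contributes at most $C2^{-k}\|f\|\,\|h\|$. It remains to treat
\[
B(f,h):=\int_a^{a+1}f(x+tb)h(x+t'b)\,db.
\]
Put $\theta:=2^{-k/6}$. The part of $\mathcal D$ with $|t-t'|\le\theta$ contributes at most $2\theta\|f\|\,\|h\|$. Call the remaining part $\mathcal D'$.

Write $h=H'$ with $\|H\|\le2^{-k}\|h\|$. Take a smooth partition of unity $\psi(\cdot-i)$, $i\in\Z$, with $\psi$ supported in $[-1,1]$. Put
\[
f_i:=f\psi(\cdot-i),\quad H_l:=H\psi(\cdot-l),\quad h_l:=H_l',\quad N_l^2:=\|h_l\|^2+4^k\|H_l\|^2.
\]
Then $\sum\|f_i\|^2\le C\|f\|^2$, $\sum N_l^2\le C\|h\|^2$, and
\[
\|H_l\|_\infty^2\le2\|H_l\|\,\|h_l\|\le2^{-k}N_l^2.
\]
With $F(b):=f_i(x+tb)h_l(x+t'b)$,
\[
\int_{\mathcal D'}B(f_i,h_l)^2=\int_{\mathcal D'}\int_a^{a+1}\!\!\int_a^{a+1}F(b)F(b')\,db\,db'.\tag{3}
\]
The part of (3) with $|b-b'|\le\theta$ is at most
\[
2\theta\int_{\mathcal D}\int_a^{a+1}F(b)^2db\le2\theta a^{-1}\|f_i\|^2N_l^2,
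\]
because $(x,t')\mapsto(x+tb,x+t'b)$ has Jacobian $b\ge a$.

In the rest of (3) keep $b$ and $t$, and replace $(x,t',b')$ by
\[
y_1:=x+tb,\qquad y_2:=x+tb',\qquad y_3:=x+t'b.
\]
The Jacobian has modulus $bt$. Put $s:=(y_3-y_1)/b=t'-t$ and $z:=y_2-y_1=t(b'-b)$. The fourth point is then $x+t'b'=y_3+z+sz/t$. For fixed $b,y_1,y_2,y_3$ the variable $t$ runs over an interval $T\subseteq[1,2]$, which is empty unless $|s|,|z|>\theta$. Integrating by parts,
\[
\Bigl|\int_Th_l\Bigl(y_3+z+\frac{sz}t\Bigr)\frac{dt}t\Bigr|
=\frac1{|sz|}\Bigl|\int_Tt\,\frac d{dt}H_l\Bigl(y_3+z+\frac{sz}t\Bigr)dt\Bigr|
\le\frac{5\|H_l\|_\infty}{\theta^2}.
\]
So this part of (3) has modulus at most
\[
5a^{-1}\theta^{-2}\|f_i\|_1^2\|h_l\|_1\|H_l\|_\infty\le Ca^{-1}\theta\|f_i\|^2N_l^2.
\]

Now $B(f_i,h_l)$ vanishes unless $|x+ta-i|\le3$ and $|x+t'a-l|\le3$. This subset of $\mathcal D$ has measure at most $36/a$, and is empty unless $|i-l|\le7a$. Two applications of Cauchy-Schwarz give
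\[
\int_{\mathcal D'}|B(f,h)|\le\frac{C\theta^{1/2}}a\sum_{|i-l|\le7a}\|f_i\|N_l\le C2^{-k/12}\|f\|\,\|h\|.\qquad\square
\]

\medskip
Let $G$ be a Borel set of finite measure, to be thought of as the set to be avoided. Let $g$ be its indicator and $g^*$ the uncentred Hardy-Littlewood maximal function of $g$. Write $g_{n,c}(y)$ for the average of $g$ over $[y,y+2^{-c}\delta_n]$, and $\CC_n$ for $\CC$ with $b=b_n$. For $t,t'\in[1,2]$ put
\[
m_n(x,t):=\frac1{\delta_n}\int_0^{3\delta_n}g(x+ta_n+y)\,dy,\qquad V_{n,c}(x,t):=\Var g_{n,c}(x+tb_n),
\]
\[
R_c(x,t,t'):=\sum_n|\CC_n(g,g)-\CC_n(g_{n,c},g_{n,c})|.
\]
Both $\PP(x+tb_n\in G)$ and $\E g_{n,c}(x+tb_n)$ are at most $m_n(x,t)$. Since $0\le g_{n,c}\le1$, also $V_{n,c}\le m_n$. For every $c$,
\[
\sum_n|\CC_n(g,g)|\le\frac12\sum_nV_{n,c}(x,t)+\frac12\sum_nV_{n,c}(x,t')+R_c.\tag{4}
\]

\head{Lemma 2 (Square-function Lemma).} \textit{For $t\in[1,2]$ and $c\ge1$:}

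(i) $\int\sup_nm_n(x,t)^2dx\le C|G|$;

(ii) $\int\sum_nV_{n,c}(x,t)\,dx\le C\omega(c)|G|$;

(iii) $\int_{\mathcal D}R_c\le C2^{-c/24}|G|$.

\pf (i) Compare $m_n$ with $a_n^{-1}\int_0^{3a_n}g(x+y)dy$, which is at most $3g^*(x)$. The difference is obtained from $g$ by a Fourier multiplier of modulus at most $C\min\{a_n|\xi|,1,(\delta_n|\xi|)^{-1}\}$. By (1) and the remark before it, the squares of these multipliers have sum at most $C$. Now use Plancherel's theorem and $\|g^*\|\le C\|g\|$.

(ii) By (2), $\int V_{n,c}\,dx$ is the integral of $|\hat g|^2$ against
\[
\sinc^2(2^{-c}\delta_n\xi)\bigl(1-\sinc^2(t\delta_n\xi)\bigr)\le C\min\{\delta_n|\xi|,\,1,\,2^c(\delta_n|\xi|)^{-1}\}.
\]
By (1) these bounds have sum at most $C\omega(c)$.

(iii) Let $g^{n,j}$ be the part of $g$ of order $j$ with respect to $\delta_n$. The corresponding parts of $g_{n,c}$ and of $g-g_{n,c}$ have norms at most $\|g^{n,j}\|$ and $C\min\{1,2^{j-c}\}\|g^{n,j}\|$. We have
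\[
\CC_n(g,g)-\CC_n(g_{n,c},g_{n,c})=\CC_n(g-g_{n,c},g)+\CC_n(g_{n,c},g-g_{n,c}),
\]
so Lemma 1 gives
\[
\int_{\mathcal D}R_c\le C\sum_{j,k}2^{-(|j|+|k|)/24}\min\{1,2^{j-c}\}\sum_n\|g^{n,j}\|\,\|g^{n,k}\|.
\]
By (1), $\sum_n\|g^{n,j}\|^2\le C|G|$ for each $j$, so the inner sum is at most $C|G|$. The sum over $j,k$ that remains is at most $C2^{-c/24}$. $\square$

\bigskip
We need the sum in (ii) to be small compared with $c$ along all powers of two at once. This is the only place where the full strength of $(S)$ is used. For $\kappa>0$ let $\Omega_\kappa$ be the set of $(x,t)\in[0,1]\times[1,2]$ such that
\[
\sup_nm_n(x,t)\le\frac12,\qquad\sum_nV_{n,c}(x,t)\le\kappa c\quad(c=1,2,4,8,\dots).
\]

\head{Lemma 3 (Uniformity Lemma).} \textit{For each $\kappa>0$, $|\Omega_\kappa|\to1$ as $|G|\to0$, uniformly in $G$.}

\pf Fix $t$, and $\varepsilon\in(0,1/2)$ to be chosen below. For a dyadic interval $Q$ put $Q^*:=Q+[0,5|Q|]$, and call $Q$ \textit{light} if $|G\cap Q^*|\le\varepsilon|Q^*|$. Let $\chi_n(x)=1$ if every dyadic $Q\ni x$ with $|Q|\ge a_n$ is light, and $\chi_n(x)=0$ otherwise. Put
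\[
S_c(x):=\sum_n\chi_n(x)\min\{V_{n,c}(x,t),\varepsilon\}.
\]
If $g^*(x)\le\varepsilon$ and $\sup_nm_n(x,t)\le\varepsilon$, then $S_c(x)=\sum_nV_{n,c}(x,t)$ for all $c$. By Lemma 2(i) this excludes a set of $x$ of measure at most $C|G|/\varepsilon^2$.

We estimate the mean oscillation of $S_c$ on a dyadic interval $Q\subseteq[0,1]$. Let $N$ be the least index with $a_N\le|Q|$, and put $w:=\omega(2c)+p+1\le C\omega(c)$. Split the sum into three ranges.

(a) $n\ge N$. These terms vanish on $Q$ unless $Q$ is light, and on $Q$ the functions $V_{n,c}$ depend only on $G\cap Q^*$. Apply Lemma 2(ii) to that set: the sum of these terms has mean at most $C\varepsilon\omega(c)$ on $Q$.

(b) $N-w<n<N$. These terms have sum between $0$ and $w\varepsilon$.

(c) $n\le N-w$. Here $\chi_n$ is constant on $Q$. The function $g_{n,c}$ has Lipschitz constant at most $2^c/\delta_n$, so $V_{n,c}$ has Lipschitz constant at most $2^{c+2}/\delta_n$ in $x$. If the range is non-empty, (1) gives
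\[
\sum_{n\le N-w}\frac1{\delta_n}\le\frac C{a_{N-1-\omega(2c)}}\le\frac{C2^{-2c}}{a_{N-1}}\le\frac{C2^{-2c}}{|Q|}.
\]
So the sum of these terms oscillates by at most $C2^{-c}$ on $Q$.

Thus, once $2^{-c}\le\varepsilon$, the dyadic $BMO$ norm of $S_c$ on $[0,1]$ is at most $C\varepsilon\omega(c)$. So is its mean over $[0,1]$, by (a) with $N=1$. The dyadic John-Nirenberg inequality [JohN] says that a function of dyadic $BMO$ norm at most $\sigma$ on $[0,1]$ differs from its mean by more than $u$ only on a set of measure at most $Ce^{-u/(C\sigma)}$. Hence
\[
|\{x\in[0,1]:S_c(x)>\kappa c\}|\le C\exp\Bigl(-\frac{\kappa c}{C\varepsilon\omega(c)}\Bigr).\tag{5}
\]
By $(S)$ there is $\beta>0$ with $c/\omega(c)\ge\beta\log j$ for $c=2^j$ and $j$ large. So we can fix $\varepsilon$ and $j_0$, independently of $G$ and $t$, such that (5) is at most $Cj^{-2}$ for $j\ge j_0$. For every $j$ the left side of (5) is also at most $C|G|/\kappa$, by Lemma 2(ii) and $\omega(c)\le c\,\omega(1)$. Its sum over $j$ therefore tends to $0$ with $|G|$, uniformly in $G$ and $t$. $\square$

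\head{Lemma 4 (Survival Lemma).} \textit{For each $\gamma>0$ there is $\eta>0$ such that, for every open $G$ with $|G|\le\eta$,}
\[
\int_0^1\PP\bigl(\exists\,t\in[1,2]\ \forall\,n:\ x+tb_n\notin G\bigr)dx\ge1-\gamma.
\]

\pf Take $0<\kappa\le10^{-3}$, and put
\[
Z_K(x):=\int_1^2\mathbf 1_{\Omega_\kappa}(x,t)\prod_{n\le K}\frac{1-g(x+tb_n)}{1-\PP(x+tb_n\in G)}\,dt.
\]
On $\Omega_\kappa$ the denominators are at least $1/2$. By independence $\int_0^1\E Z_K\,dx=|\Omega_\kappa|$, and
\[
\E Z_K(x)^2\le\int_1^2\!\!\int_1^2\mathbf 1_{\Omega_\kappa}(x,t)\mathbf 1_{\Omega_\kappa}(x,t')\exp\Bigl(4\sum_n|\CC_n(g,g)|\Bigr)dt\,dt'.
\]
Let $\lambda(x,t,t')$ be the least $c\in\{1,2,4,\dots\}$ with $R_c\le\kappa$. By Lemma 2(iii), for such $c$ the set $\{\lambda>c\}$ has measure at most $C2^{-c/24}|G|/\kappa$. By (4) with $c=\lambda$, the integrand above is at most $e^{8\kappa\lambda}$. As $16\kappa\le0.016<(\log2)/24$,
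\[
\int_0^1\E Z_K^2\,dx\le e^{8\kappa}+\frac{C|G|}\kappa\sum_{c=1,2,4,\dots}e^{16\kappa c}2^{-c/24}\le e^{8\kappa}+\frac{C|G|}\kappa.
\]
By Cauchy-Schwarz, the set of $(x,U_1,U_2,\dots)$ with $Z_K(x)>0$ has product measure at least
\[
|\Omega_\kappa|^2\big/\bigl(e^{8\kappa}+C|G|/\kappa\bigr).
\]
Choose $\kappa$ small, and then $\eta$ by Lemma 3, so that this is at least $1-\gamma$. On that set some $t\in[1,2]$ has $x+tb_n\notin G$ for all $n\le K$. The sets on which such a $t$ exists are closed and decrease with $K$. On their intersection a single $t$ serves for all $n$, by compactness, since $G$ is open. $\square$

\bigskip
\noindent\textit{Proof of Theorem 1.} By inner regularity we may take $E$ compact. Given $\gamma$, take $\eta\le1/2$ as in Lemma 4. For $\tau=2^{-m}$, call a dyadic interval $[y,y+\tau)$ \textit{full} if $|(y,y+6\tau)\setminus E|\le\eta\tau$. The full intervals have total length at most $2|E|$. By Lebesgue's density theorem, the measure of the part of $E$ that they miss tends to $0$ as $m\to\infty$.

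If $x\in[y,y+\tau)$ and $t\in[\tau,2\tau]$, every $x+tb_n$ lies in $(y,y+6\tau)$. Rescale each full interval to $[0,1)$ and apply Lemma 4 to the image of $(y,y+6\tau)\setminus E$. We find that the set of $(x,U_1,U_2,\dots)$ with $x\in E$ for which no $t\in[\tau,2\tau]$ works has measure at most $2\gamma|E|+o(1)$. As $\gamma$ is arbitrary, this measure tends to $0$. By Fatou's lemma, almost every $(x,U_1,U_2,\dots)$ with $x\in E$ admits such a $t$ for infinitely many $m$. Fubini's theorem completes the proof. $\square$

\head{3. Combinatorial preliminaries}

\medskip
In this section $(a_n)$ is \textit{not} sparse, and
\[
a_1\le1/2,\qquad a_{n+1}\le a_n/8.\tag{6}
\]
Define integers $1\le\alpha_1<\alpha_2<\cdots$ by $2^{-\alpha_n}\le a_n<2^{1-\alpha_n}$. A \textit{block} is a finite interval of positive integers. Its \textit{density} is the proportion of its members that are among the $\alpha_n$. We index blocks by words in the letters $1,\dots,M$; the \textit{children} of the word $w$ are $w1,\dots,wM$.

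\head{Lemma 5 (Tree Lemma).} \textit{Let $A\ge1$. For arbitrarily large $M$, with $d:=3^M$, there are blocks $I_v,I_v'$, indexed by the words $v$ of lengths $1,\dots,d$, with the following properties. For each word $w$ of length less than $d$:}

(i) \textit{the blocks $I_{w1},I_{w1}',I_{w2},I_{w2}',\dots,I_{wM},I_{wM}'$ are consecutive, in this order, and have a common length $L\ge M^{3d}$;}

(ii) \textit{they lie in $I_w'$ if $w$ is non-empty;}

(iii) \textit{each has density at least $A/M$.}

\pf Some block of length $c+1$ contains at least $\omega(c)$ of the $\alpha_n$. As $(S)$ fails, there are blocks of arbitrarily large length $\ell$ and density at least $12A/\log\log\ell$. Put $M:=\lfloor\frac12\log\log\ell\rfloor$, so that the density is at least $4A/M$. Put
\[
\ell_0:=M^{3d}(2M)^{4^M}.
\]
For large $\ell$ we have $\log\ell_0\le5^M\le\log\ell$. Covering our block by at most $2\ell/\ell_0$ blocks of length $\ell_0$, we find one of these, $J$ say, of density at least $2A/M$.

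Divide $J$ into $2M$ equal parts, and repeat this for $4^M$ generations. \textit{Retain} a block of the subdivision if it and all its ancestors have density at least $A/M$. The maximal blocks not retained contain at most $A\ell_0/M$ of the $\alpha_n$. So the retained blocks of the last generation fill a proportion at least $A/M$ of $J$.

Say that a retained block has \textit{rank} $\ge0$. Say that a block has rank $\ge k+1$ if it, or one of its descendants, has all $2M$ parts of rank $\ge k$. Blocks of any rank $\ge k$ are retained. Let $X_h$ be binomial with parameters $h$ and $1/(2M)$. Suppose that a block has $h$ generations below it and does not have rank $\ge k$. We claim that retained blocks of the last generation fill a proportion at most $\PP(X_h<k)$ of it. (This is a standard count for trees; compare [PacST].)

The claim is clear if $k=0$ or $h=0$. Otherwise no part has rank $\ge k$, and some part does not have rank $\ge k-1$. By induction the proportion is at most
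\[
\Bigl(1-\frac1{2M}\Bigr)\PP(X_{h-1}<k)+\frac1{2M}\PP(X_{h-1}<k-1)=\PP(X_h<k).
\]

For $h=4^M$ and $M$ large we have $\E X_h\ge2d$, and Chebyshev's inequality gives $\PP(X_h<d)\le8M/4^M<A/M$. So $J$ has rank $\ge d$. Choose a block in $J$ whose parts all have rank $\ge d-1$, and name the parts $I_1,I_1',\dots,I_M,I_M'$. Repeat inside each $I_i'$, and so on for $d$ steps. $\square$

\bigskip
Fix an integer $q\ge1$, put $\rho:=2^{-q}$, and apply Lemma 5 with $A:=100/\rho$. From now on $M$ is large in terms of $q$ and $p$, and $o(1)$ refers to $M\to\infty$. There are at most $2M^d$ words, and the blocks $I_v$ are pairwise disjoint. Put $l_v:=\max I_v$. A \textit{cell of level} $l$ is an interval $[k2^{-l},(k+1)2^{-l})$ with $k\in\Z$.

\head{Definitions.} Suppose given, for each non-empty word $v$, a union $\Sigma_v$ of cells of level $l_v$. Suppose also given, for each word $v$ of length $d$, a union $\Gamma_v$ of cells of level $l_v+q$.

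A point $y$ is \textit{routed} as follows. From a word $w$ of length less than $d$ it moves to $wi$, where $i<M$ is least with $y\in\Sigma_{wi}$. If there is no such $i$, it \textit{defaults at} $w$ and moves to $wM$. Let $G_w$ be the set of those $y$ which, started at $w$, end at a word $v$ with $y\in\Gamma_v$. Routes start at the empty word unless stated otherwise. Put
\[
G:=G_\emptyset,\qquad T_v:=\Sigma_v\cap G_v.
\]
Each $T_v$ is a union of cells of level $\max I_v'$.

Let $W_v$ consist of the $n$ with $\alpha_n\in I_v$, leaving out the first $M^d$ and the last $M^d$ of them. The \textit{tests at} $w$ are the pairs $(v,n)$ with $v=wi$, $i<M$ and $n\in W_v$. With $L$ as in Lemma 5(i), each such $W_v$ has at least $AL/(2M)$ members. So
\[
25L/\rho\le\#\{\text{tests at }w\}\le ML,\tag{7}
\]
and for each test
\[
a_{n+p}\ge2^{1-l_v},\qquad2^{\max I_v'}a_n\le2^{2L}.\tag{8}
\]
Given numbers $b_n\in[a_n,2a_n]$, say that $(x,t)$ is \textit{caught at} $w$ if $x+tb_n\in T_v$ for some test $(v,n)$ at $w$.

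Finally, call $x$ \textit{interior} if, for every $v$, the points $x$ and $x+2^{3-M^d-\min I_v}$ lie in the same cell of level $\min I_v-1$. The non-interior points of $[0,1]$ have measure at most $2M^d2^{2-M^d}=o(1)$.

\head{Lemma 6 (Routing Lemma).} \textit{Let $t\in[1,2]$. Suppose that $x$ is interior, that its route defaults at $w$, and that $(x,t)$ is caught at $w$. Then $x+tb_n\in G$ for some $n$.}

\pf Take a test $(v,n)$ at $w$ with $y:=x+tb_n\in T_v$. We have $0<tb_n<2^{3-\alpha_n}$ and $\alpha_n\ge\min I_v+M^d$. So $x$ and $y$ lie in the same cell of level $\min I_v-1$.

Consider the sets $\Sigma_u$ consulted on the route of $x$ before $\Sigma_v$. Each such $u$ is an ancestor of $v$, or an earlier sibling of $v$ or of an ancestor. Hence $l_u<\min I_v$, and $x$ and $y$ receive the same answers. So $y$ reaches $w$ and passes over the children before $v$. As $y\in\Sigma_v$ it moves to $v$, and as $y\in G_v$ it lies in $G$. $\square$

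\head{4. Avoidance theorems: non-sparse sequences}

\medskip
Call a positive null sequence $(b_n)$, random or not, \textit{avoidable} if for each $\varepsilon>0$ there is a non-random Borel set $F$ with $|F\cap[0,1]|\le\varepsilon$ and the following property. Outside an event of probability at most $\varepsilon$, $F$ meets $\{x\}\cup\{x+tb_n:n\ge1\}$ for all $x\in[0,1]$ and $t\in[1,2]$. A sequence with an avoidable subsequence is avoidable.

\head{Lemma 7 (Scaling Lemma).} \textit{Suppose that $(2^jb_n)$ is avoidable for every $j\in\Z$. Then for each $\varepsilon>0$ there is a compact $E\subseteq[0,1]$ with $|E|>1-\varepsilon$ which almost surely contains no affine copy of $(b_n)$.}

\pf For $j\in\Z$ and $k\ge1$ take a set $F_{jk}$ for the sequence $(2^jb_n)$ and the tolerance $\varepsilon2^{-|j|-k-3}$. Remove all the sets $F_{jk}$ and $1-F_{jk}$ from $[0,1]$. Let $E$ be a compact subset of what remains, with $|E|>1-\varepsilon$.

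Almost surely, for each $j$ some $F_{jk}$ has the property above. If $E$ contained all the $x+tb_n$, it would contain their limit $x$. For $t\in[2^j,2^{j+1}]$ this contradicts $E\cap F_{jk}=\emptyset$. For $t<0$ argue in the same way with $1-E$. $\square$

\head{Theorem 2 (Avoidance Theorem: random version).} \textit{Suppose that $(a_n)$ is not sparse, and let $(b_n)$ be a random perturbation of it. For each $\varepsilon>0$ there is a compact $E\subseteq[0,1]$ with $|E|>1-\varepsilon$ which almost surely contains no affine copy of $(b_n)$.}

\pf The hypotheses are invariant under scaling, so by Lemma 7 it is enough to show that $(b_n)$ is avoidable.

\medskip
Case (i): $\omega(1)=\infty$. For each $r$ there is $n$ with $a_{n+r+p}>a_n/2$, and then $a_n<2a_r$. For $n\le k\le n+r$ both $a_k$ and $\delta_k$ lie in $(a_n/2,a_n]$. So $[a_k,a_k+\delta_k]$ contains $[3a_n/4,a_n]$ or $[a_n,5a_n/4]$. One of these two intervals, $I$ say, occurs for at least half of these $k$.

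Let $F$ consist of intervals of length $\varepsilon a_n/16$, repeated with period $a_n/8$. For large $r$ we have $|F\cap[0,1]|\le\varepsilon$. For $t\in[1,2]$ each $x+tI$ contains a whole component of $F$. With probability tending to $1$ as $r\to\infty$, the $b_k$ meet every subinterval of $I$ of length $\varepsilon a_n/32$. When they do, every copy with $t\in[1,2]$ meets $F$.

\medskip
Case (ii): $\omega(1)<\infty$. Keep every $\omega(3)$-th term, and drop finitely many terms. This preserves $(P)$, and changes $\omega$ by at most a bounded factor. So we may assume (6) and use \S3.

The $l$-th binary digit of $y$ is $\lfloor2^ly\rfloor$ mod $2$. Let $\Sigma_v$ be the set where digit $l_v$ is $1$. Let $\Gamma_v$ be the set where digits $l_v+1,\dots,l_v+q$ are $0$. All these digit positions are distinct, and there are at most $\nu:=(q+2)M^d$ of them. Digits are independent under Lebesgue measure on $[0,1]$. So $|G\cap[0,1]|=\rho$, and the points of $[0,1]$ that never default have measure $(1-2^{1-M})^d=o(1)$.

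Let $F$ consist of $G$, the points that never default, and the non-interior points. Then $|F\cap[0,1]|\le\rho+o(1)$. As $q$ is arbitrary, Lemma 6 reduces the theorem to the following claim: with probability $1-o(1)$, every $(x,t)\in\R\times[1,2]$ is caught at every $w$.

Fix $w$, and let $L$ be as in Lemma 5(i). For a child $v$ of $w$, the set $T_v$ has period $2^{1-l_v}$ and fills a proportion $\rho/2$ of each period. It is determined by a set $D_v\subseteq[l_v,\max I_v']$ of our digit positions. Put $\theta:=\rho/(8\nu)$ and
\[
T_v^\circ:=\{y\in T_v:\ \operatorname{dist}(2^ly,\Z)>\theta\text{ for all }l\in D_v\}.
\]
This set has the same period, and fills a proportion at least $\rho/4$. For a test $(v,n)$, the point $x+tb_n$ is uniform on an interval at least one period long, by (8) and $(P)$. So it lies in $T_v^\circ$ with probability at least $\rho/8$. Different tests use different $U_n$. By (7), for fixed $(x,t)$,
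\[
\PP\bigl(x+tb_n\notin T_v^\circ\text{ for all tests }(v,n)\text{ at }w\bigr)\le(1-\rho/8)^{25L/\rho}\le e^{-3L}.\tag{9}
\]

Divide $\R/2\Z$ into arcs of length $\theta/2$, and $[1,2]$ into intervals of length $\theta2^{-2L-2}$. Classify the pairs $(x,t)$ by the arcs containing $2^lx$, for all our digit positions $l$, and by the interval containing $t$. As $L\ge M^{3d}$, the number of classes is at most
\[
(4/\theta)^\nu\,2^{2L+2}/\theta\le e^{2L}.
\]
Let $(x,t)$ and $(x',t')$ be in the same class, let $(v,n)$ be a test, and let $l\in D_v$. By (8), $2^l(x+tb_n)$ and $2^l(x'+t'b_n)$ differ by at most $\theta$ modulo $2$. So $x'+t'b_n\in T_v^\circ$ implies $x+tb_n\in T_v$.

Apply (9) to one representative of each class. Outside an event of probability $e^{-L}$, every pair is then caught at $w$. Summing over $w$ gives at most $2M^d\exp(-M^{3d})=o(1)$, which proves the claim. $\square$

\bigskip
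For an unperturbed sequence the randomness must come from the set instead.

\head{Theorem 3 (Avoidance Theorem: deterministic version).} \textit{Suppose that $a_{n+1}\le a_n/2$ for all $n$, and that $(a_n)$ is not sparse. For each $\varepsilon>0$ there is a compact $E\subseteq[0,1]$ with $|E|>1-\varepsilon$ which contains no affine copy of $(a_n)$.}

\pf As before we may assume (6), and it is enough to show that $(a_n)$ is avoidable. Use \S3 with $b_n=a_n$ and $p=0$. Put each cell of level $l_v$ into $\Sigma_v$ with probability $1/2$, and each cell of level $l_v+q$ into $\Gamma_v$ with probability $\rho$, all choices being independent. For fixed $y$ we have $\PP(y\in G)=\rho$ and $\PP(y\in T_v)=\rho/2$, and $y$ never defaults with probability $(1-2^{1-M})^d$.

Fix $x$, $w$ and $t\in[1,2]$. We check that the events $\{x+ta_n\in T_v\}$, for the tests $(v,n)$ at $w$, are independent. Different children $v$ involve disjoint families of choices. For a given $v$, the event $\{y\in T_v\}$ involves only choices for cells inside the cell of level $l_v$ containing $y$. By (6) and (8), the points $x+ta_n$ with $n\in W_v$ lie in distinct cells of that level. Hence, by (7), $(x,t)$ fails to be caught at $w$ with probability at most $e^{-3L}$.

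Now let $t$ run over $[1,2]$. By (8), each $x+ta_n$ with $n\in W_v$ crosses at most $2^{2L}+1$ endpoints of cells of level $\max I_v'$. So $[1,2]$ splits into at most $ML(2^{2L}+1)+1\le e^{2L}$ non-random intervals, on each of which every test point stays in one such cell. Summing over these intervals and over $w$, we find that for fixed $x$, with probability at least $1-2M^d\exp(-M^{3d})$, the pair $(x,t)$ is caught at $w$ for all $t$ and $w$.

Let $X$ be the set of $x\in[0,1]$ for which this fails, or which never default, or which are not interior. It is a finite union of intervals and points. By Fubini's theorem $\E|(G\cup X)\cap[0,1]|\le\rho+o(1)$. Fix an outcome satisfying this bound, and put $F:=G\cup X$. By Lemma 6, $F$ has the required property. $\square$

\head{Corollary.} \textit{Erd\H{o}s's conjecture holds for every decreasing null sequence with}
\[
a_n/a_{n+1}\le(\log\log(1/a_n))^{o(1)}.
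\]

\pf Form a subsequence $(a_k')$ by letting $a_{k+1}'$ be the first term not exceeding $a_k'/2$. Then $u_k:=\log(1/a_k')$ satisfies $u_{k+1}-u_k=o(\log\log u_k)$, so $u_k=o(k\log\log k)$. For the function $\omega$ of this subsequence we have $u_{1+\omega(c)}-u_1\ge c\log2$. These two facts are incompatible with $(S)$, so Theorem 3 applies. $\square$

\head{5. Complements}

\medskip
\noindent1. \textit{Category.} Let $E$ be comeagre in an open interval $I$. For small $t>0$ there is an interval of $x$ for which all $x+ta_n$ lie in $I$. To keep them in $E$ one need only avoid countably many meagre sets of $x$. So category shows no threshold. The measure-category duality of Theorem KBD, and of its affine form in [BinO], fails for whole sequences in every case covered by Theorem 3.

\medskip
\noindent2. \textit{The order of the quantifiers.} Theorem 1 fixes the set before the perturbation is drawn, while Erd\H{o}s's conjecture lets the set depend on the sequence. Theorem 1 does restrict any proof of the conjecture: for sparse $(a_n)$, a countable family of sets of positive measure can exclude only a null set of perturbations. For $1/n!$ this remains so even when the terms are prescribed to relative accuracy $n^{-p}$, for any fixed $p$.

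\medskip
\noindent3. \textit{Random covering.} For fixed $x$, the question is whether the independent random sets $\{t:x+tb_n\notin E\}$ cover an interval. This is a relative of Dvoretzky's problem of covering a circle by random arcs, where the exact criterion is due to Shepp [She] and the second-moment argument to Billard; see [Kah]. Here the covering sets have no prescribed shape, and Lemmas 1--3 take the place of the explicit formula for the overlap of two arcs.

\medskip
\noindent4. \textit{The iterated logarithm.} The two halves of the proof meet for the following heuristic reason. Write $\mu:=c/\omega(c)$ for the mean spacing of the terms, in octaves. To exclude all dilations at resolution $2^{-c}$, about $\mu$ windows of length $c$ must act together. By (5) the chance of this is exponentially small in $\mu$, and so is the chance of a default in \S3. There are about $\log c$ essentially different window lengths up to $c$. The balance is at $\mu\approx\log\log c$.

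\medskip
\noindent5. \textit{Questions.} Two problems remain.

(a) Is some sparse sequence universal? Theorem 1 suggests that Erd\H{o}s's conjecture may be false for sufficiently fast sequences.

(b) Can one random parameter replace the infinitely many in $(P)$? For instance, does each set of positive measure contain an affine copy of $(s^{n^2})$ for almost every $s\in(0,1)$?

\begin{center}
\textbf{References}
\end{center}

{\parindent=0pt

[BinO] N. H. Bingham and A. J. Ostaszewski, Uniformity and self-neglecting functions. arXiv:1301.5894 (2013).

[BorD] D. Borwein and S. Z. Ditor, Translates of sequences in sets of positive measure. \textsl{Canad. Math. Bull.} \textbf{21} (1978), 497-498.

[Bou] J. Bourgain, Construction of sets of positive measure not containing an affine image of a given infinite structure. \textsl{Israel J. Math.} \textbf{60} (1987), 333-344.

[Eig] S. J. Eigen, Putting convergent sequences into measurable sets. \textsl{Studia Sci. Math. Hungar.} \textbf{20} (1985), 411-412.

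[Erd] P. Erd\H{o}s, Problems. \textsl{Math. Balkanica} \textbf{4} (1974), 203-204.

[Fal] K. J. Falconer, On a problem of Erd\H{o}s on sequences and measurable sets. \textsl{Proc. Amer. Math. Soc.} \textbf{90} (1984), 77-78.

[FenLX] D.-J. Feng, C.-K. Lai and Y. Xiong, Erd\H{o}s similarity problem via bi-Lipschitz embedding. \textsl{Int. Math. Res. Not.} (2024).

[IosY] A. Iosevich and A. Yavicoli, The geometric case of the Erd\H{o}s Similarity Conjecture. A human exposition of the OpenAI proof. arXiv:2611.02454 (2026).

[JiaX] K. Jiang and L. Xi, The Erd\H{o}s similarity problem for null sequences with adjacent ratios bounded below. arXiv:2610.11449 (2026).

[JohN] F. John and L. Nirenberg, On functions of bounded mean oscillation. \textsl{Comm. Pure Appl. Math.} \textbf{14} (1961), 415-426.

[JunLM] Y. Jung, C.-K. Lai and Y. Mooroogen, Fifty years of the Erd\H{o}s similarity conjecture. \textsl{Res. Math. Sci.} \textbf{12} (2025).

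[Kah] J.-P. Kahane, \textsl{Some random series of functions}. 2nd ed., Cambridge University Press, 1985.

[Kes] H. Kestelman, The convergent sequences belonging to a set. \textsl{J. London Math. Soc.} \textbf{22} (1947), 130-136.

[Kol] M. N. Kolountzakis, Infinite patterns that can be avoided by measure. \textsl{Bull. London Math. Soc.} \textbf{29} (1997), 415-424.

[Kom] P. Komj\'ath, Large sets not containing images of a given sequence. \textsl{Canad. Math. Bull.} \textbf{26} (1983), 41-43.

[Ope1] OpenAI, The dyadic case of the Erd\H{o}s similarity conjecture. Preprint, 25 September 2026, github.com/openai/math.

[Ope2] OpenAI, The geometric case of the Erd\H{o}s similarity conjecture. Preprint, 5 October 2026, github.com/openai/math.

[PacST] J. Pach, J. Solymosi and G. Tardos, Remarks on a Ramsey theory for trees. \textsl{Combinatorica} \textbf{32} (2012), 473-482.

[She] L. A. Shepp, Covering the circle with random arcs. \textsl{Israel J. Math.} \textbf{11} (1972), 328-345.

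}
\end{document}
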